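# Delocalised eta invariants and the Atiyah–Patodi–Singer theorem for arbitrary discrete groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the range of Lott's delocalised eta invariants of spin manifolds of positive scalar curvature, with no hypothesis on the group. They always converge, they vanish on elements of infinite order, and on torsion classes they satisfy no linear relation except a parity relation. In particular, the Atiyah–Patodi–Singer and Cheeger–Gromov rho invariants of such metrics vanish for every torsion-free fundamental group. We also prove the equivariant Atiyah–Patodi–Singer formula of Hochs, Wang and Wang for every element of every discrete group, when the boundary has positive scalar curvature. Invertibility alone does not suffice: we construct an invertible spin Dirac operator whose delocalised eta integral diverges exponentially.

## 1. Introduction

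Let a countable discrete group $\Gamma$ act properly, isometrically and cocompactly on a manifold $Y$, with an equivariant Dirac operator $D$. Choose $\chi\in C_c^\infty(Y)$ with $\sum_\gamma\chi(\gamma y)^2=1$. For an invariant kernel $k$ and a conjugacy class $(g)$, put
$$\operatorname{Tr}_g(k)=\sum_{\gamma\in(g)}\int\chi(y)^2\operatorname{tr}\big(\gamma k(\gamma^{-1}y,y)\big)\,dy .$$
Lott's delocalised eta invariant [Lo] is
$$\eta_g(D)=\frac1{\sqrt\pi}\int_0^\infty \operatorname{Tr}_g(De^{-tD^2})\,\frac{dt}{\sqrt t}.$$
It is the boundary term in the equivariant Atiyah–Patodi–Singer (APS) theorem of Hochs, Wang and Wang [HWW]. For discrete groups they assume that $(g)$ has polynomial growth, in order to make the integral converge, and they suggest that the formula should hold more generally.

### Previous results

We write psc for positive scalar curvature.

* **Convergence.** For invertible $D$, convergence is known for classes of polynomial growth [Lo, PS1] and for hyperbolic groups [Pu]. It is also known when the spectral gap is large compared with the exponential growth rate [CWXY]. The general invertible case is listed as open in [WXY1]. The divergent example in [PS2] is not invertible.
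* **Index theory.** Wang, Xie and Yu [WXY2] construct an index in $K_*(\ell^1\Gamma)$ and prove an APS formula when the scalar curvature exceeds a threshold given by the growth rate of $\Gamma$. They ask whether psc alone forces the $\ell^1$-index of a closed manifold to vanish.
* **Vanishing.** For torsion-free groups, the rho invariants of psc metrics are known to vanish under the maximal Baum–Connes conjecture [PS1, HR]. That hypothesis fails for many groups with property (T), and counterexamples to the reduced conjecture have now been announced [O2].
* **Non-vanishing.** Lower bounds on psc bordism groups by numbers of torsion elements are known for finite groups [BG], for classes of polynomial growth [PS2], for finitely embeddable groups [WY], and under rational injectivity of the Baum–Connes map [BZ].

Group hypotheses were recently removed from the *primary* obstructions to psc [M+, Ah]. We remove them for the secondary invariants above.

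### Results

Let $\operatorname{Pos}_d(B\Gamma)$ be the bordism group of closed psc spin $d$-manifolds with a $\Gamma$-covering. For odd $d$, let $F_d(\Gamma)$ be the space of finitely supported complex functions $f$ on the nontrivial conjugacy classes of finite order that satisfy
$$f(g^{-1})=(-1)^{(d+1)/2}f(g).$$

**Theorem A.** *Let $\Gamma$ be any countable group. Let $N$ be a closed psc spin manifold of odd dimension $d$, and let $D$ be the Dirac operator on a $\Gamma$-covering of $N$.*

1. *For every $g\ne e$, the integral $\eta_g(D)$ converges absolutely and is an invariant of psc bordism.*
2. *It vanishes if $g$ has infinite order, and it vanishes for all but finitely many classes $(g)$.*
3. *For $d\ge5$, the map $\rho=(\eta_g)_{(g)\neq(e)}$ induces a surjection $\operatorname{Pos}_d(B\Gamma)\otimes\mathbb C\to F_d(\Gamma)$.*

**Corollary B.** *Let $N$ be a closed connected psc spin manifold of odd dimension $d$, with fundamental group $\Gamma$.*

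1. *If $\Gamma$ is torsion-free, then the Cheeger–Gromov rho invariant and all APS rho invariants of the Dirac operator vanish.*
2. *If $d\geq5$, then $\operatorname{rank}\operatorname{Pos}_d(B\Gamma)\ge\dim F_d(\Gamma)$. If also $F_d(\Gamma)\ne0$, then $N$ has infinitely many concordance classes of psc metrics up to diffeomorphism.*

Call a Dirac operator *Bochner positive* if $D^2=\nabla^*\nabla+\mathcal R$ with $\mathcal R\ge a>0$ for a constant $a$. For the spin Dirac operator of a cocompact manifold this means psc. Write $\tau_g(f)=\sum_{\gamma\in(g)}f(\gamma)$, a continuous trace on $\ell^1\Gamma$.

**Theorem C.** *Let a countable discrete group $\Gamma$ act properly, isometrically and cocompactly on an even-dimensional manifold $M$ with boundary $Y$. Let $D$ be an equivariant twisted $\mathrm{Spin}^c$-Dirac operator. Suppose that near $Y$ all structures are products, with $D^+=\sigma(-\partial_u+D_Y)$, and that $D_Y$ is Bochner positive.*

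*Then $D$ has an index $\operatorname{ind}D\in K_0(\ell^1\Gamma)$. For every $g\in\Gamma$ the invariant $\eta_g(D_Y)$ converges, and*
$$\tau_g(\operatorname{ind}D)=\int_{M^g}\chi_g^2\operatorname{AS}_g(D)-\tfrac12\eta_g(D_Y).$$
*If $D$ itself is Bochner positive, then $\operatorname{ind}D=0$.*

Here $u$ is the outward coordinate, $\operatorname{AS}_g$ is the Atiyah–Segal–Singer integrand, and $\chi_g$ is a cutoff function for the centraliser of $g$. The left side is the $g$-index of [HWW]. For $Y=\emptyset$, the last assertion answers the question of [WXY2] in even dimensions.

**Theorem D.** *There are a finitely presented group $\Gamma$, an element $g$, and a $\Gamma$-covering of a closed spin $3$-manifold, whose Dirac operator satisfies $|D|\ge5/24$ and*
$$\operatorname{Tr}_g(De^{-tD^2})=\tfrac43\operatorname{Re}\big(\lambda e^{-t\lambda^2}\big)+O(e^{at})\qquad(t\to\infty),$$
*where $\lambda=-\frac18+\frac i3$ and $a<\frac{55}{576}=-\operatorname{Re}\lambda^2$. Hence the integral defining $\eta_g(D)$ diverges exponentially.*

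As in [PS2], the covering in Theorem D is induced from a subgroup and is not connected. I do not settle whether an invertible example exists on a universal covering.

Convergence comes from heat semigroup domination [HSU], which gives decay in $L^1$. Heat kernel estimates are also the key to the simplicial volume theorem of [M+]. The hardest step is Theorem A(2), which rests on a Bass-type theorem proved in Section 4.

## 2. Estimates in $L^1$

In this section $X$ is a complete proper $\Gamma$-manifold with an equivariant Dirac operator $D$. We assume that $X$ is cocompact, or cocompact with a cylindrical end attached, or a cylinder $Y\times\mathbb R$. On cylinders we take $\chi$ independent of $u$.

Then $X$ has bounded geometry, so its balls have at most exponential volume. For $t$ in a bounded interval, the heat kernel $k_t$ has the following standard properties [CGT].

* **(H1)** $|\nabla^ak_t(x,y)|\le Ct^{-(\dim X+a)/2}e^{-d(x,y)^2/Ct}$.
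* **(H2)** If two such operators agree on a ball of radius $r\ge1$, then on the concentric ball of radius $r/2$ their heat kernels differ by $O(e^{-r^2/Ct})$, with all derivatives.

All kernels below are invariant and vanish between different components. For $\varepsilon\ge0$, let $\|k\|_\varepsilon$ be the larger of
$$\sup_x\int|k(x,y)|e^{\varepsilon d(x,y)}dy\qquad\text{and}\qquad\sup_y\int|k(x,y)|e^{\varepsilon d(x,y)}dx .$$
This norm is submultiplicative. Also put
$$|k|_\varepsilon=\iint\chi(y)^2|k(x,y)|e^{\varepsilon d(x,y)}dx\,dy .$$
By invariance, $\chi(y)$ may be replaced by $\chi(x)$ here. It follows that $|Tk|_\varepsilon$ and $|kT|_\varepsilon$ are at most $\|T\|_\varepsilon|k|_\varepsilon$.

Let $\mathcal S_\varepsilon$ be the space of kernels with $|D^akD^b|_\varepsilon<\infty$ for all $a,b$. Let $\mathcal L^1$ denote the trace class.

**Lemma 2.1.** *The space $\mathcal S_\varepsilon$ is an algebra of smooth kernels. The map $k\mapsto\sum k_\gamma\gamma$, where $k_\gamma=\chi\gamma k\chi$, is a continuous homomorphism $\mathcal S_\varepsilon\to\ell^1(\Gamma,\mathcal L^1)$, and $\operatorname{Tr}_gk=\sum_{\gamma\in(g)}\operatorname{Tr}k_\gamma$. If $X$ is connected and $\varepsilon>0$, then $\sum e^{\varepsilon'|\gamma|}\|k_\gamma\|_{\mathcal L^1}<\infty$ for some $\varepsilon'>0$, where $|\gamma|$ is word length.*

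*Proof.* By elliptic and Sobolev estimates, each $C^l$ norm of $k$ on a product of unit balls is bounded by the $L^1$ norms of finitely many $D^akD^b$ on the doubled balls. The constants are uniform.

Write $\chi=\sum\chi_i$, with uniformly smooth pieces supported in unit balls whose $\Gamma$-translates have bounded overlap. The trace norm of $\chi_i\gamma k\chi_j$ is bounded by one of these $C^l$ norms. Summing over $i,j,\gamma$ gives continuity. The same local estimate gives $\|D^akD^b\|_\varepsilon<\infty$, so $\mathcal S_\varepsilon$ is an algebra.

Multiplicativity follows from $\sum_\gamma\gamma\chi^2\gamma^{-1}=1$. For the last assertion, the Švarc–Milnor lemma gives $d(\gamma x,y)\ge c|\gamma|-C$ for $x,y\in\operatorname{supp}\chi$. ∎

**Lemma 2.2.** *If $D$ is Bochner positive, then $\|e^{-tD^2}\|_\varepsilon\le Ce^{-ct}$ for all $t>0$, for some $\varepsilon,c>0$.*

*Proof.* Let $s$ be a compactly supported smooth section, and put $f=e^{2at}|e^{-tD^2}s|^2$. Bochner's formula gives $(\partial_t+d^*d)f\le0$, and $f$ tends to zero at spatial infinity by (H1). The maximum principle gives
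$$\|e^{-tD^2}s\|_\infty\le e^{-at}\|s\|_\infty .$$
Since the kernel is symmetric, $\|e^{-tD^2}\|_0$ is at most $e^{-at}$ times the rank of the bundle.

Fix $t_0$ for which this is at most $1/4$. By (H1), for small $\varepsilon>0$ we have $\|e^{-t_0D^2}\|_\varepsilon\le1/2$, and $\|e^{-tD^2}\|_\varepsilon$ is bounded for $t\le t_0$. Now use submultiplicativity. ∎

On a cocompact manifold, $e^{-D^2}\in\mathcal S_\varepsilon$ by (H1). So for Bochner positive $D$ and $t\ge1$, the two lemmas give
$$|D^ae^{-tD^2}|_\varepsilon\le C_ae^{-ct},\qquad \sum_{(g)}\big|\operatorname{Tr}_g(De^{-tD^2})\big|\le Ce^{-ct}.\tag{2.1}$$

## 3. Proof of Theorem C

Attach the cylinder $Y\times[0,\infty)$ to $M$, and fix a small $\varepsilon>0$.

**The index.** A *parametrix* is a kernel $R$ with $\|R\|_\varepsilon<\infty$ such that $S_0=1-RD^+$ and $S_1=1-D^+R$ lie in $\mathcal S_\varepsilon$. These identities show that multiplication by $R$ on either side preserves $\mathcal S_\varepsilon$. As in [CM], the matrix
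$$p_R=\begin{pmatrix}S_0^2&S_0(1+S_0)R\\ S_1D^+&1-S_1^2\end{pmatrix}$$
is idempotent. Parametrices form a convex set, so the class
$$\operatorname{ind}D=[p_R]-[\operatorname{diag}(0,1)]\in K_0(\ell^1(\Gamma,\mathcal L^1))=K_0(\ell^1\Gamma)$$
does not depend on $R$. The last equality is continuity of $K$-theory, since finite matrices are dense in $\mathcal L^1$. The same argument works with weights. So by Lemma 2.1:

> **(3.1)** If $M$ is connected, then $\operatorname{ind}D$ is a difference of idempotent matrices $p=\sum p_\gamma\gamma$ with $\sum e^{\varepsilon'|\gamma|}\|p_\gamma\|<\infty$ for some $\varepsilon'>0$.

For $K\in\mathcal S_\varepsilon$ we have $\operatorname{Tr}_g(KD^+)=\operatorname{Tr}_g(D^+K)$. Indeed, $(KD^+)_\gamma=\sum_{\alpha\beta=\gamma}K_\alpha D^+_\beta$, only finitely many $D^+_\beta$ are nonzero, and integration by parts gives $\operatorname{Tr}(K_\alpha D^+_\beta)=\operatorname{Tr}(D^+_\beta K_\alpha)$. Taking $K=S_0R=RS_1$ yields
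$$\tau_g(\operatorname{ind}D)=\operatorname{Tr}_gS_0^2-\operatorname{Tr}_gS_1^2=\operatorname{Tr}_gS_0-\operatorname{Tr}_gS_1 .$$

If $D$ is Bochner positive, then $R=\int_0^\infty D^-e^{-sD^+D^-}ds$ has finite norm by (H1) and Lemma 2.2. It is an exact inverse, so $\operatorname{ind}D=0$.

**A parametrix.** We use a variant of the construction in [HWW]. Let $D_C$ be the operator on $Y\times\mathbb R$, and put
$$P_t=\int_t^\infty e^{s\partial_u^2}e^{-sD_Y^2}(\partial_u+D_Y)\sigma^{-1}ds=e^{-tD_C^-D_C^+}(D_C^+)^{-1}.$$
By (2.1), if $\varepsilon^2<c$ then $P_t$ and all its derivatives have finite norm $\|\cdot\|_\varepsilon$.

Choose $\phi(u)$ equal to $0$ on $M$ and to $1$ for $u\ge1$. Set
$$R=\int_0^tD^-e^{-sD^+D^-}ds+\phi P_t\phi,\qquad H_t=e^{-tD^2}-\phi e^{-tD_C^2}\phi .$$
Since $[D^+,\phi]=-\sigma\phi'$, we find
$$S_0=H_t^+-\phi P_t\sigma\phi',\qquad S_1=H_t^-+\phi'\sigma P_t\phi .$$

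The terms containing $\phi'$ lie in $\mathcal S_\varepsilon$, because $\phi'$ has cocompact support. To treat $H_t$, take $y$ at height $u\ge2$. Apply (H2) for $x$ within distance $u/4$ of $y$, and (H1) for the other $x$. The weighted $x$-integral of each derivative of $H_t(x,y)$ is then $O(e^{Cu-u^2/Ct})$. Hence $H_t\in\mathcal S_\varepsilon$, and $R$ is a parametrix.

**The formula.** On the diagonal, the kernel of $e^{s\partial_u^2}$ equals $(4\pi s)^{-1/2}$ and that of $e^{s\partial_u^2}\partial_u$ vanishes. Since $\int2\phi\phi'\,du=1$,
$$\tau_g(\operatorname{ind}D)=\operatorname{Str}_gH_t-\frac1{2\sqrt\pi}\int_t^\infty\operatorname{Tr}_g(D_Ye^{-sD_Y^2})\frac{ds}{\sqrt s}.$$
The cylinder kernel contributes nothing to the pointwise supertrace, because $\sigma$ intertwines its two halves.

Let $t\to0$. The region $u\ge2$ contributes $o(1)$ to $\operatorname{Str}_gH_t$, by the estimate just made. On the rest, $\chi$ has compact support. All but finitely many $\gamma$ move this support a distance at least $1$ from itself, and by (H1) these $\gamma$ contribute $o(1)$ in total. For the remaining $\gamma$, the local equivariant index theorem [BGV, Ch. 6] gives
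$$\operatorname{Str}_gH_t\longrightarrow\sum_{\gamma\in(g)}\int_{M^\gamma}\chi^2\operatorname{AS}_\gamma(D)=\int_{M^g}\chi_g^2\operatorname{AS}_g(D).$$
So the eta integral also converges at $0$, and the formula holds. ∎

## 4. Traces of exponentially decaying idempotents

**Theorem 4.1.** *Let $\Gamma$ be finitely generated. Let $p=\sum p_\gamma\gamma$ be an idempotent matrix with $\sum e^{\varepsilon|\gamma|}\|p_\gamma\|<\infty$ for some $\varepsilon>0$. Then $\tau_g(p)\neq0$ for only finitely many classes $(g)$, all of finite order.*

This is a weighted case of the $\ell^1$-Bass conjecture [BCM]. A proof of the Bass conjecture for $\mathbb C\Gamma$ is given in [O1], and I recall an $\ell^1$ version being announced with it. I therefore claim no priority for the statement. The proof below uses neither result.

In the spirit of Burghelea's description of cyclic homology, we express $\tau_g(p)$ through a high power of the Euler class of the rotation action on loops in $\Gamma$. We then choose a random connection that makes this power very small on all loops that are not too long.

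In this section, $C$ and $c$ denote positive constants depending only on $\Gamma$ and its generating set.

### 4.1 Loops and connections

Put $d(x,y)=|x^{-1}y|$, and let $B_r$ be the ball of radius $r$ about $e$. Let $Z$ be the centraliser of $g$. It acts on the left on $\Gamma$ and on $V=\langle g\rangle\backslash\Gamma$. Let $n=2m$ be a large even integer.

For $j\in\{n-1,n\}$, a *$j$-list* is a sequence $(x_i)_{i\in\mathbb Z}$ in $\Gamma$ with $x_{i+j+1}=gx_i$. The increments $\gamma_i=x_{i-1}^{-1}x_i$ identify $Z$-orbits of lists with tuples $(\gamma_0,\dots,\gamma_j)$ whose product lies in $(g)$. Put $\ell_i=1+|\gamma_i|$.

Let $P_j$ be the set of nondecreasing real sequences $(s_i)$ with $s_{i+j+1}=s_i+n$. A list and a point of $P_j$ define a *loop*
$$X(s)=x_i\quad(s_i\le s<s_{i+1}),\qquad X(s+n)=gX(s).$$
The vector field $\partial=\sum_{i=0}^j\partial/\partial s_i$ generates translations, and the quotient $P_j/\mathbb R$ is a $j$-simplex.

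A *section of frequency $k\ne0$* is a complex function $\zeta$ of the loop, smooth on $P_j$ for each list, with $\partial\zeta=ik\zeta$. For a locally finite family of sections $\zeta_\alpha$, put
$$\Theta_0=\tfrac12\sum_{i=0}^j(s_{i+1}-s_{i-1})\,ds_i,\qquad \Theta=\Theta_0+\sum_\alpha k_\alpha^{-1}\operatorname{Im}(\bar\zeta_\alpha\,d\zeta_\alpha),$$
$$E=\Theta(\partial)=n+\sum_\alpha|\zeta_\alpha|^2 .$$
Here $\Theta_0/n$ is Kontsevich's connection on the space of polygons. Give one-forms the norm $|\sum a_ids_i|^2=\sum|a_i|^2/\ell_i^2$, and set
$$w_\alpha=\frac{|d\zeta_\alpha|^2}{|k_\alpha|},\qquad G=\Big(\frac nE\Big)^m\prod_\alpha(1+w_\alpha).$$

Our families will be random. A section is *active* at a loop unless it almost surely vanishes there together with its differential. A random family is *admissible* if:

* the law of $\Theta$ is $Z$-invariant;
* at most $n$ sections are active at each loop, and all $|k_\alpha|\ge n^{-2}$;
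* each moment of $\zeta_\alpha$ and $|d\zeta_\alpha|$ is bounded uniformly in $\alpha$, the list and the point of $P_j$.

**Lemma 4.2.** *For large $n$ and any admissible family,*
$$|\tau_g(p)|\le(3e)^n\sum_{\gamma_0\cdots\gamma_n\in(g)}|\operatorname{tr}(p_{\gamma_0}\cdots p_{\gamma_n})|\;\ell_0\cdots\ell_n\;\sup_{s_0=0}\mathbb E\,G .$$

*Proof.* The forms $\theta=\Theta/E$ and $\theta_0=\Theta_0/n$ are translation invariant and take the value $1$ on $\partial$. They are compatible with shifting the index $i$, and with deleting $x_i$ on the face $s_i=s_{i+1}$. Hence $(d\theta)^m-(d\theta_0)^m=d\Xi$ on the simplices, where
$$\Xi=(\theta-\theta_0)\wedge\sum_{a+b=m-1}(d\theta)^a(d\theta_0)^b$$
has the same compatibilities.

For such a family $\omega$ of $j$-forms, put
$$\langle\omega\rangle=\sum_{\gamma_0\cdots\gamma_j\in(g)}\operatorname{tr}(p_{\gamma_0}\cdots p_{\gamma_j})\;\mathbb E\int_{P_j/\mathbb R}\omega .$$
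These sums converge absolutely, since the expectations grow polynomially in the $\ell_i$.

By Stokes' theorem and $p^2=p$, each face contributes $\pm\langle\Xi\rangle$ to $\langle d\Xi\rangle$. A cyclic shift preserves the trace and reverses the orientation of an $(n-1)$-simplex, so $\langle\Xi\rangle=0$. Thus $\langle(d\theta)^m\rangle=\langle(d\theta_0)^m\rangle$.

We have $d\Theta_0=\sum ds_{i+1}\wedge ds_i$, and the slice $s_0=0$ of $P_n$ has volume $n^n/n!\le e^n$. Therefore
$$\langle(d\theta_0)^m\rangle=\pm\frac{m!\,n^m}{n!}\,\tau_g(p),\qquad\text{and}\qquad\frac{m!\,n^m}{n!}\ge1 .$$

On this slice, the density of $(d\theta)^m$ is the coefficient of $ds_0\cdots ds_n$ in
$$\theta\wedge(d\theta)^m=E^{-m-1}\Theta\wedge(d\Theta)^m .$$
The form $d\Theta$ is a sum of decomposable two-forms: $n+1$ of norm at most $1$, and one of norm at most $w_\alpha$ for each $\alpha$. We have $|\Theta_0|\le n$. The summand $\Theta_\alpha$ of $\Theta$ satisfies
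$$\Theta_\alpha\wedge d\Theta_\alpha=0,\qquad|\Theta_\alpha|\le n|\zeta_\alpha|(1+w_\alpha).$$
Also $\sum|\zeta_\alpha|\le E$, since at most $n$ sections are active. Expanding and using Hadamard's inequality bounds the density by
$$\ell_0\cdots\ell_n\,m!\,E^{-m}\,2^{n+1}(n+1)\prod(1+w_\alpha)\le3^n\ell_0\cdots\ell_n\,G.\qquad∎$$

Given $L\ge2$, call an $n$-list and its loops *short* if $\sum_{i=0}^n\ell_i\le Ln$.

**Proposition 4.3.** *For all $L\geq2$ and $\delta>0$ there is an $R$ with the following property. If $g$ has infinite order, or if $(g)\cap B_R=\emptyset$, then for all large even $n$ there is an admissible family such that, on the slice $s_0=0$,*
$$\mathbb EG\le C^n\ \text{ for all $n$-lists},\qquad\mathbb EG\le\delta^n\ \text{ for short lists}.$$

The point is that $C$ does not depend on $L$ or $\delta$.

*Proof of Theorem 4.1.* Put $A=\sum(1+|\gamma|)e^{\varepsilon(1+|\gamma|)/2}\|p_\gamma\|$, using the trace norm. For $g$ as in the proposition, Lemma 4.2 gives
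$$|\tau_g(p)|\le(3e)^nA^{n+1}\big(\delta^n+C^ne^{-\varepsilon Ln/2}\big).$$
Choose $\delta$ small and $L$ large, and let $n\to\infty$. Only finitely many classes meet $B_R$. ∎

The rest of this section proves Proposition 4.3.

### 4.2 Smoothing a loop

Fix $\lambda$ with $\sum e^{-\lambda|\gamma|/2}<\infty$. Fix a probability density $\phi$ with $\sqrt\phi\in C_c^\infty(-1,1)$, and put $\phi_K(s)=\phi(s/K)/K$. The constant $K$ will be large, and $n$ much larger. For $y\in\Gamma$, define
$$S_s(y)=\lambda\int\phi_K(s-u)\,d(X(u),y)\,du,\qquad\nu_s(y)=\frac{e^{-S_s(y)}}{\sum_{y'}e^{-S_s(y')}} .$$
Let $\bar\nu_s$ be the image in $V$ of the probability measure $\int\phi_K(s-u)\nu_u\,du$. It is $n$-periodic in $s$.

Choose a smooth $\Phi$ with $0\le\Phi'\le1$, with $\Phi=0$ on $[0,1/n]$, and with $\Phi(t)\ge t-2/n$. Put
$$\psi_s=\Phi(\sqrt{\bar\nu_s})\in\ell^2(V),\qquad\|\psi\|^2=\frac1n\int_0^n\|\psi_s\|^2ds\le1 .$$
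At a given loop, $\psi$ and $d\psi$ are supported on a set of at most $Cn^3$ points of $V$, because such points receive mass at least $cn^{-2}$ from $\int_0^n\nu_u\,du$.

The Fourier coefficients
$$z_k=\frac1n\int_0^ne^{iks}\psi_s\,ds,\qquad k\in\tfrac{2\pi}n\mathbb Z,$$
satisfy $\partial z_k=ikz_k$.

The derivative of $S_s(y)$ in $s_i$ is at most $C\ell_i/K$ in absolute value, and it vanishes unless $|s-s_i|\le K$ modulo $n$. The same then holds for $\log\bar\nu_s$ and for the vector $\psi_s$, with $2K$ in place of $K$. This gives the first estimate below. The second follows from the Cauchy–Schwarz inequality and $\int\phi_K'^2/\phi_K\le C/K^2$:
$$|dz_k|^2\le C/n,\qquad\|\partial_s\psi_s\|\le C/K.\tag{4.1}$$

Write $[\,\cdot\,]$ for images in $V$. If $d(X(u),y)\le a$ whenever $|u-s|\le2K$, the triangle inequality gives
$$\bar\nu_s\big(V\setminus[yB_r]\big)\le Ce^{2\lambda a-\lambda r/2}.\tag{4.2}$$
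In particular, at a short loop with $s_0=0$, both $\psi$ and $d\psi$ are supported in $[x_0B_{CLn}]$.

For $b\ge1$ put
$$Q_b=2^{b-2}\log K,\qquad\beta_b=e^{-Q_b},\qquad\sigma_b=\beta_b^{1/10}.$$
*Band $b$* consists of the frequencies $\beta_b^2<k\le\beta_b$. It has at most $\beta_bn$ elements, and the bands partition the frequencies in $(0,K^{-1/2}]$. Let $\Pi_b$ be the Fourier projection onto band $b$. Let $\mu_v$ be the fraction of time that $[X]$ spends at $v\in V$.

**Lemma 4.4.** *For large $K$ there is $M=M(K,L)$ such that, for large $n$, every short loop satisfies at least one of the following:*

* *(i) $\mu_v\ge1/M$ for some $v$;*
* *(ii) $\|\Pi_b\psi\|^2\ge1/(6b^2)$ for some $b$.*

*Proof.* For all but a fraction $1/100$ of the times $s$, the jumps within $2K$ of $s$ have total length at most $400KL$. By (4.2), there is $r=r(K,L)$ with $\bar\nu_s([X(s)B_r])\ge0.9999$ at these times. Let $\psi^*_s$ be the restriction of $\psi_s$ to $[X(s)B_r]$ at these times, and zero at the others. For large $n$,
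$$\|\psi^*\|^2\ge0.98,\qquad\|\psi-\psi^*\|\le0.11 .$$

Take $M=100|B_{2r}|$ and suppose that (i) fails. The vectors $\psi_s^*$ and $\psi^*_{s'}$ are orthogonal unless $[X(s')]\in[X(s)B_{2r}]$. For each $s$, this happens for at most a fraction $1/100$ of the times $s'$. So the mean of $\psi^*$ has norm at most $0.1$, and $\|z_0\|\le0.21$.

By (4.1), the frequencies $|k|>K^{-1/2}$ contribute at most $C/K$ to $\|\psi\|^2$. Since $\psi$ is real, $\sum_b\|\Pi_b\psi\|^2\ge1/3$. This exceeds $\sum1/(6b^2)$, so (ii) holds. ∎

The next lemma is the reason for smoothing. It gives nets of arbitrarily high precision whose size does not depend on $K$.

**Lemma 4.5.** *Let $K$ be large. For each short list and each $b$, there is a set of at most $e^{CLn}$ of its loops $X'$ with $s_0=0$, such that each of its loops $X$ with $s_0=0$ satisfies $\|\Pi_b(\psi(X)-\psi(X'))\|\le\sigma_b$ for some $X'$.*

*Proof.* Write $\beta=\beta_b$. It suffices to cover the vectors $\Pi_b\psi(X)$ by $e^{CLn}$ balls of radius $C\beta^{1/8}$. We use Maurey's method of random rounding.

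For perturbed times $s_i'$, periodic but not necessarily monotone, put
$$S'_s(y)=S_s(y)+\lambda\sum_{i\in\mathbb Z}\big(d(x_{i-1},y)-d(x_i,y)\big)\int_{s_i}^{s'_i}\phi_K(s-u)\,du .$$
This depends only on the list and the $s_i'$. Define $\nu'$ and $\psi'$ from it as before. Let $J(s)$ be the number of $i$ with $|s_i-s|\le2K+1$. Its average over $s$ is at most $CK$.

*Case $b\le4$, so that $\beta\ge K^{-4}$.* Round each of $s_1,\dots,s_n$ independently to a neighbouring point $s_i'$ of $\ell_i^{-1}\mathbb Z$, with $\mathbb Es_i'=s_i$. The integer parts of the $s_i$ have at most $4^n$ possibilities. So, as $X$ varies, there are at most $4^n\prod(\ell_i+1)\le e^{CLn}$ outcomes.

For fixed $s$ and $y$, the difference $W=S_s(y)-S'_s(y)$ is a sum of at most $J(s)$ independent terms. Each is $O(1/K)$ and has mean $O(1/K^2)$. If $J(s)\le K^2$, Hoeffding's lemma gives
$$\mathbb E(e^{W/2}-1)^2\le CJ(s)/K^2 .$$
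The vector $\sqrt{\nu'_s}$ is the normalisation of $e^{W/2}\sqrt{\nu_s}$. Hence
$$\mathbb E\big\|\sqrt{\nu_s}-\sqrt{\nu'_s}\big\|^2\le CJ(s)/K^2,$$
and this is trivial if $J(s)>K^2$. Squared Hellinger distance is jointly convex and does not increase under maps. Therefore $\mathbb E\|\psi-\psi'\|^2\le C/K\le C\beta^{1/4}$.

*Case $b\ge5$, so that $\beta\le K^{-8}$.* Keep each unit interval of $[0,n)$ independently with probability $q=\beta^{1/2}$. Let $\mathcal K$ be the union of the kept intervals. The restriction of $\psi$ to a unit interval has Fourier coefficients of norm at most $1/n$, so
$$\mathbb E\big\|\Pi_b(\psi-q^{-1}1_{\mathcal K}\psi)\big\|^2\le\beta/q=\beta^{1/2}.$$
Let $I$ be the set of $i\in\{1,\dots,n\}$ with $s_i$ within $2K+1$ of $\mathcal K$ modulo $n$. Then $\mathbb E|I|\le CKqn\le C\beta^{3/8}n$. Fix $\mathcal K$ for which both quantities are at most three times these bounds.

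Round $s_i$ to a multiple of $1/(\ell_i\lceil\beta^{-2}\rceil)$ if $i\in I$, and to an integer otherwise. For $s\in\mathcal K$ we get $\|\psi_s-\psi'_s\|^2\le C\beta^2J(s)/K$. So $q^{-1}\Pi_b1_{\mathcal K}\psi'$ is within $C\beta^{1/4}$ of $\Pi_b\psi$.

The number of possible triples $(\mathcal K,I,s')$ is at most $e^{CLn}\exp\big(C\beta^{3/8}\log(1/\beta)\,n\big)$, which is again of the form $e^{CLn}$. ∎

We choose these nets in a way that depends only on the increments of the list.

### 4.3 Sections for case (i)

Fix a smooth function $h\colon\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The following lemma is the only place where the hypothesis on $g$ is used.

**Lemma 4.6.** *Given $L$ and $M,\Lambda\geq1$, there is an $R$ with the following property. For $g$ as in Proposition 4.3 and large $n$, there is a deterministic admissible family such that:*

* *at most $n/2$ sections are active at each loop, and $\prod(1+w_\alpha)\le2^n$;*
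* *$\sum|\zeta_\alpha|^2\ge\Lambda n$ at each short loop satisfying (i).*

*Proof.* We will choose a large $K'$ and then a large $r$. For $v=[y]$ put
$$A_v=\{f\in\langle g\rangle:y^{-1}fy\in B_r\}.$$
This set does not depend on the lift $y$, is unchanged when $Z$ moves $v$, and has at most $|B_r|$ elements.

We claim that there is a character $\omega_v$ of $\langle g\rangle$ with
$$\operatorname{Re}\omega_v\ge\tfrac12\ \text{ on }A_v,\qquad\omega_v(g)=e^{i\vartheta_v},\qquad\vartheta\le|\vartheta_v|\le\pi,$$
where $\vartheta>0$ does not depend on $v$. Put $T=6^{|B_r|}$ and $R=Tr$.

* If $g$ has infinite order or order greater than $T$, fix $T+1$ distinct characters. Two of them take values in the same sixth of the circle at every point of $A_v$. Use their quotient.
* If $g$ has order at most $T$, then $A_v$ does not generate $\langle g\rangle$, since otherwise $y^{-1}gy\in B_R$. Use a nontrivial character that is trivial on $A_v$.

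Choose $\omega_v$ as a function of $A_v$ alone.

Let $F_v(s)=\omega_v(f)$ if $X(s)=fy$ with $f\in\langle g\rangle$, and let $F_v(s)=0$ if $[X(s)]\ne v$. For $k\in(2\pi\mathbb Z-\vartheta_v)/n$ with $|k|\le1/K'$, define
$$\hat F_v(k)=\frac1n\int_0^ne^{iks}F_v(s)\,ds,\qquad\zeta_{v,k}=2M\sqrt{\Lambda n}\;h(2M\mu_v-1)\,\hat F_v(k).$$
The integrand is $n$-periodic, so $\zeta_{v,k}$ has frequency $k$. Changing $y$ multiplies it by a constant phase, so the resulting one-form is $Z$-invariant.

At most $2M$ points $v$ are active at a loop. Each has at most $n/K'$ frequencies, and $|d\zeta_{v,k}|^2\le C\Lambda M^4$. By Stirling's formula,
$$\prod(1+w_{v,k})\le\Big(C\Lambda M^4n^2\,(C\Lambda M^4K')^{n/K'}\Big)^{2M}.$$
The first assertion follows for $K'$ large in terms of $M$ and $\Lambda$, and then $n$ large.

For the second, choose an even Schwartz probability density $\varphi$ whose Fourier transform is nonnegative and supported in $[-1/K',1/K']$. Then
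$$\sum_{|k|\le1/K'}|\hat F_v(k)|^2\ge\int\varphi(u)\,\frac1n\int_0^n\operatorname{Re}F_v(s)\overline{F_v(s+u)}\,ds\,du .$$
By the choice of $\omega_v$,
$$\operatorname{Re}F_v(s)\overline{F_v(s+u)}\ge\tfrac12|F_v(s)||F_v(s+u)|-\tfrac3{2r}\,d(X(s),X(s+u)).$$
The first term contributes at least $\mu_v^2/2$, because $\hat\varphi\ge0$. On a short loop, the average of $d(X(s),X(s+u))$ is at most $L|u|$. So for $r$ large, the sum is at least $1/(4M^2)$ whenever $\mu_v\ge1/M$. ∎

### 4.4 Gaussian sections for case (ii)

For $k$ in band $b$, put
$$N_k=Q_b^{-1/2}\,n\,\|z_k\|^2,\qquad\hat z_k=z_k/\|z_k\|.$$
Let $\xi_{k,a}(v)$, for $1\le a\le n$ and $v\in V$, be independent standard complex Gaussians. Define
$$\zeta_{k,a}=\beta_b^{-1}\,h(N_k-a)\;\xi_{k,a}\cdot\hat z_k,\qquad\text{where }\ \xi\cdot z=\sum_v\xi(v)z(v).$$
This section is active only if $a<N_k$. Call it *full* if $a\le N_k-1$. For each $k$, at most one active section is not full. For large $K$ there are at most $\sum N_k\le m/2$ active sections.

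Our family consists of these sections and those of Lemma 4.6. It is admissible. We first estimate $\mathbb EG$, and then modify the law of $\xi$.

The function $G$ is the average of
$$G_u=\prod_\alpha e^{-u|\zeta_\alpha|^2}(1+w_\alpha)$$
over $u>0$, against the probability density $n^mu^{m-1}e^{-nu}/(m-1)!$. The factors of $G_u$ are independent.

*Full sections.* By (4.1),
$$|d\hat z_k|^2/k\le c_k:=CQ_b^{-1/2}/(kN_k).$$
The weight $e^{-u|\zeta_{k,a}|^2}$ has mean $(1+u\beta_b^{-2})^{-1}$. Weighting by it gives a centred Gaussian law with smaller covariance. Therefore
$$\mathbb E\,e^{-u|\zeta_{k,a}|^2}(1+w_{k,a})\le\frac{1+\beta_b^{-2}c_k}{1+u\beta_b^{-2}}\le\max(1,u^{-1})(1+c_k).\tag{4.3}$$
Within band $b$ we have $\sum N_k\le Q_b^{-1/2}n$ and $\sum1/k\le CnQ_b$. Since $\log(1+c_k)\le\log Q_b+c_k/Q_b$,
$$\sum_kN_k\log(1+c_k)\le n\sum_bQ_b^{-1/2}(\log Q_b+C)\le Cn .$$

*Other active sections.* Here $N_k>1$, and (4.1) gives $|dN_k|^2\le CN_k$. So $\mathbb E(1+w_{k,a})\le C\beta_b^{-4}N_k$. The product of these bounds is at most
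$$e^{\sum N_k}\prod_b(C\beta_b^{-4})^{\beta_bn}\le C^n .$$

Together with Lemma 4.6, this proves that at every loop
$$\mathbb EG_u\le C^n\max(1,u^{-1})^{m/2}.\tag{4.4}$$
For $u_0\le1$, the range $u\le u_0$ therefore contributes at most $C^nu_0^{m/2}$ to $\mathbb EG$. Taking $u_0=1$ shows that
$$\mathbb EG\le C^n\quad\text{at every loop}.\tag{4.5}$$

Now fix $u_0=u_0(\delta)$ so that the contribution of $u\le u_0$ is at most $\delta^n/8$. In case (i), the bound (4.4) improves by a factor $e^{-u\Lambda n}$. So for $\Lambda$ large,
$$\mathbb EG\le\delta^n/4\quad\text{at short loops satisfying (i)}.\tag{4.6}$$

*Bad events.* Let $X'$ be a net point for band $b$, and mark its data with primes. Put
$$T_b=\frac{Q_b^{-1/2}n}{45b^2},\qquad\mathcal I=\{(k,a):k\text{ in band }b,\ 1\le a\le N'_k/2-1\}.$$
Let $\mathcal E(X',b)$ be the event that $|\xi_{k,a}\cdot\hat z'_k|\le\sigma_b^{1/4}$ for at least $T_b$ pairs in $\mathcal I$. Then
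$$\mathbb P(\mathcal E(X',b))\le2^n\sigma_b^{T_b/2}=2^ne^{-nQ_b^{1/2}/(900b^2)}\le\pi_K^n,\qquad\pi_K:=2e^{-c\sqrt{\log K}}.\tag{4.7}$$

Suppose that a short loop $X$ satisfies (ii) for the band $b$, and let $X'$ be as in Lemma 4.5. We claim that for large $K$,
$$\mathbb E\big[G\,1_{\mathcal E(X',b)^c}\big]\le\delta^n/4 .\tag{4.8}$$

First, $\|\Pi_b\psi'\|^2\ge1/(7b^2)$, so
$$|\mathcal I|\ge\frac{Q_b^{-1/2}n}{14b^2}-2\beta_bn\ge3T_b .$$
Call $k$ *stable* if $\|z_k-z'_k\|\le\sigma_b^{1/2}\|z_k'\|$. The unstable frequencies satisfy $\sum\|z'_k\|^2\le\sigma_b$, so they account for at most $T_b$ pairs in $\mathcal I$. For a stable pair in $\mathcal I$, the section is full at $X$, and $\|\hat z_k-\hat z'_k\|\le2\sigma_b^{1/2}$.

Outside the bad event, at least $T_b$ stable pairs satisfy
$$|\xi_{k,a}\cdot\hat z_k'|>\sigma_b^{1/4}.\tag{4.9}$$
Let $u\ge u_0$, and consider the weighted Gaussian law used in (4.3). Under it, $\xi_{k,a}\cdot\hat z_k'$ has standard deviation at most
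$$\beta_bu_0^{-1/2}+2\sigma_b^{1/2}\le3\sigma_b^{1/2}.$$
So (4.9) has probability at most $\exp(-\sigma_b^{-1/2}/9)$ under this law.

A nonnegative Hermitian form $w$ in complex Gaussians satisfies $\mathbb Ew^2\le2(\mathbb Ew)^2$. By Cauchy–Schwarz, imposing (4.9) therefore improves the bound (4.3) by a factor
$$\sqrt2\exp(-\sigma_b^{-1/2}/18)\le\sigma_b^{1/2}.$$
Summing over the at most $2^n$ sets of pairs, we improve (4.4) by the factor $2^n\sigma_b^{T_b/2}\le\pi_K^n$. Since $\pi_K\to0$ as $K\to\infty$, this proves (4.8).

### 4.5 Removing the bad events

We use one round of resampling in the style of Moser and Tardos.

Consider the bad events for all net points and all nonempty bands, with short lists taken modulo $\langle g\rangle$. This collection is $Z$-invariant. Each event $\mathcal E$ depends only on the variables at the points of $U_{\mathcal E}=[x_0B_{CLn}]$.

There are at most $e^{CLn}$ short tuples of increments. So by Lemma 4.5, each $v\in V$ lies in at most $e^{CLn}$ of the sets $U_{\mathcal E}$. By (4.7), for $K$ large in terms of $L$ and $\delta$, every $U\subset V$ with $|U|\le e^{CLn}$ satisfies
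$$\Sigma(U):=\sum_{U_{\mathcal E}\cap U\ne\emptyset}\mathbb P(\mathcal E)\le\tfrac18\min\big(1,(\delta/C_1)^n\big),$$
where $C_1$ is the constant in (4.5).

Give the events independent uniform priorities. Among the events that occur, greedily select a maximal family with pairwise disjoint sets $U_{\mathcal E}$. This is well defined almost surely, because the overlap graph has bounded degree and so has no infinite path of monotone priorities. Replace $\xi$ by an independent copy on the selected sets, and call the result $\tilde\xi$.

The law of $\tilde\xi$ is $Z$-invariant and has uniformly bounded moments. So the sections built from $\tilde\xi$ still form an admissible family.

Fix a loop. Let $U$ be $[x_0B_{CLn}]$ if the loop is short, and otherwise the support of $\psi$ and $d\psi$. Then $G$ depends only on the variables in $U$.

Let $\mathcal F$ be a fixed family of events whose sets are disjoint and meet $U$. The field obtained by resampling on these sets has the law of $\xi$. It is independent of the events in $\mathcal F$, which are mutually independent. So the outcome in which $\mathcal F$ is exactly the family of selected events meeting $U$ contributes at most $\mathbb EG(\xi)\prod_{\mathcal F}\mathbb P(\mathcal E)$. Summing over nonempty $\mathcal F$ gives
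$$\mathbb EG(\tilde\xi)\le\mathbb E\big[G(\xi);\ \text{no selected set meets }U\big]+(e^{\Sigma(U)}-1)\,\mathbb EG(\xi).$$

The second term is at most $\delta^n/4$. The first is at most $C^n$ by (4.5), and at most $\delta^n/4$ in case (i) by (4.6). If no selected set meets $U$, then by maximality no event with $U_{\mathcal E}\subset U$ occurs. So in case (ii) the first term is at most $\delta^n/4$ by (4.8).

The constants are chosen in the order $u_0,\Lambda,K,M,K',r,R$, independently of $g$, and $n$ is chosen last. This proves Proposition 4.3. ∎

## 5. Proofs of Theorem A and Corollary B

**Theorem A(1).** The action is free, so (H1) gives
$$\sum_{(g)\ne(e)}|\operatorname{Tr}_g(De^{-tD^2})|=O(e^{-1/Ct})\qquad(t\le1).$$
Together with (2.1), this shows that the integral defining $\rho=(\eta_g)$ converges absolutely in $\ell^1$ of the nontrivial classes. For a psc null-bordism, both the index and the fixed point term in Theorem C vanish. So $\rho$ is a bordism invariant.

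The invariant is also natural. Let $\varphi\colon\Gamma\to\Gamma'$ be a homomorphism. The heat kernel of the induced $\Gamma'$-covering is obtained by summing over $\ker\varphi$. By absolute convergence,
$$\eta_{g'}=\sum_{(g):\ \varphi(g)\in(g')}\eta_g\qquad(g'\ne e).\tag{5.1}$$

**Theorem A(2).** We use the acyclic embedding trick, familiar from work of Chang and Weinberger on rho invariants.

The Kan–Thurston cone $C\Gamma$ is the semidirect product of the boundedly supported functions $\mathbb Q\to\Gamma$ with the boundedly supported permutations of $\mathbb Q$. It is acyclic [KT, §3]. The group $\Gamma$ embeds in it as the functions supported at $0$. Conjugating such a function moves its support and conjugates its value, so distinct classes of $\Gamma$ remain distinct in $C\Gamma$.

Since $d$ is odd,
$$\Omega_d^{\rm spin}(BC\Gamma)\otimes\mathbb Q=\Omega^{\rm spin}_d\otimes\mathbb Q=0 .$$
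So for some $l\ge1$, the union of $l$ copies of $N$ bounds a compact connected spin manifold $W$ over $BC\Gamma$. Extend the metric over $W$, as a product near the boundary.

Apply Theorem C to the universal covering $\widetilde W$. For $\gamma\ne e$ in $\pi_1W$ it gives
$$\eta_\gamma(D_{\partial\widetilde W})=-2\tau_\gamma(\operatorname{ind}D_{\widetilde W}).$$
By (3.1) and Theorem 4.1, this is supported on finitely many classes, all of finite order.

Let $\Gamma'\subset C\Gamma$ be generated by $\Gamma$ and the image of $\pi_1W$. By (5.1), the invariant $\rho$ of the $\Gamma'$-covering of $\partial W$ is also supported on finitely many classes of finite order. By (5.1) again, its value at $g\in\Gamma\setminus\{e\}$ is $l\,\eta_g(D)$.

**Theorem A(3).** Self-adjointness gives $\eta_{g^{-1}}=\overline{\eta_g}$. The spinor bundle has an equivariant antilinear isometry that commutes with $D$ if $d\equiv3\pmod 4$, and anticommutes with $D$ if $d\equiv1\pmod4$. So $\rho$ takes values in $F_d(\Gamma)$.

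For finite cyclic groups and odd $d\ge5$, the values of $\rho$ span $F_d$. This is a theorem of Botvinnik and Gilkey ([BG, Theorem 2.1 and its proof]; see also [PS2, §2]). For general $\Gamma$, the space $F_d(\Gamma)$ is spanned by the images under (5.1) of the spaces $F_d$ of its finite cyclic subgroups. ∎

**Corollary B(1).** Let $\alpha$ be a finite-dimensional unitary representation of $\Gamma$, and let $D_\alpha$ be the twisted operator on $N$. Summing the heat kernel over $\Gamma$ and using absolute convergence gives
$$\eta(D_\alpha)=\dim\alpha\cdot\eta_e+\sum_{(g)\ne(e)}\operatorname{tr}\alpha(g)\,\eta_g,$$
where $\eta_e$ is the $L^2$-eta invariant. If $\Gamma$ is torsion-free, the sum vanishes by Theorem A(2). So $\eta(D_\alpha)/\dim\alpha=\eta_e$ for all $\alpha$, which is the assertion.

**Corollary B(2).** The rank bound follows from Theorem A(3).

If $F_d(\Gamma)\ne0$, there is a class $x$ induced from a finite cyclic group with $\rho(x)\ne0$. Odd-dimensional spin bordism groups of finite groups are finite. So, after taking a multiple, $x$ is zero in $\Omega_d^{\rm spin}(B\Gamma)$. By the surgery theorem, every class $[N]+jx$ is then represented by a psc metric on $N$ [PS2, §2.1].

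The number $\sum_{(g)\ne(e)}|\eta_g|$ is unbounded on these metrics, and it is a concordance invariant. It is also invariant under diffeomorphisms. Indeed, these permute the classes, and a change of orientation or spin structure changes each $\eta_g$ only by a sign. ∎

## 6. Proof of Theorem D

**The operator.** Let $G$ be the connected triple cover of $PSL_2(\mathbb R)$. Its Lie algebra has the basis
$$X=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad Y=\tfrac12\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad Z=\tfrac12\begin{pmatrix}0&1\\-1&0\end{pmatrix},$$
with $[X,Y]=Z$, $[Z,X]=-Y$ and $[Z,Y]=X$. Give $G$ the left-invariant metric and spin structure defined by the orthonormal frame $X,Y,2Z$.

Let $\sigma_j$ be the Pauli matrices, and let Clifford multiplication be $-i\sigma_j$. The structure constants of the frame are $-2,-2,\frac12$. The zeroth-order term of $D$ is $-\frac14$ times their sum. Thus
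$$D=A-2i\sigma_3Z+\tfrac78=A+2\sigma_3J-\tfrac18,$$
where $A=-i(\sigma_1X+\sigma_2Y)$ and $J=-iZ+\tfrac12\sigma_3$.

Let $\Omega=-X^2-Y^2+Z^2$ be the Casimir operator. The bracket relations give
$$[A,J]=0,\qquad A\sigma_3=-\sigma_3A,\qquad A^2=\Omega-\tfrac14+J^2 .$$
Hence
$$(D+\tfrac18)^2=A^2+4J^2=\Omega-\tfrac14+5J^2.\tag{6.1}$$
Since $\exp(6\pi Z)=1$, the spectrum of $J$ lies in $\frac16+\frac13\mathbb Z$. Therefore $|D|\ge\frac13-\frac18=\frac5{24}$.

Choose a cocompact Fuchsian surface group of genus $4$ with real algebraic matrix entries. Its Euler number $\pm6$ is divisible by $3$, so it lifts to a subgroup $H\subset G$. Our manifold is $H\backslash G$.

Each $\gamma\in H\setminus\{e\}$ is conjugate in $G$ to $z_\gamma\exp(\ell_\gamma X)$, for a unique central $z_\gamma$ and a unique $\ell_\gamma>0$. Put
$$S=\{\gamma\ne e:z_\gamma=1\}.$$
This set is closed under conjugation and under taking nonzero powers.

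**The trace over $S$.** Let $f_t(x)=xe^{-tx^2}$. For real $r$, take the sum of the three principal series representations of $G$ with $\Omega=\frac14+r^2$, one for each central character. It contains each weight in $\frac13\mathbb Z$ once.

On its spinors, each eigenspace of $J$ is two-dimensional, and $D+\frac18$ is traceless there. By (6.1), the trace of $f_t(D)$ in this representation is
$$h_t(r)=\sum_{j\in\frac16+\frac13\mathbb Z}\ \sum_\pm f_t\Big(-\tfrac18\pm\sqrt{r^2+5j^2}\Big).$$
This is an even entire function with Gaussian decay in horizontal strips. Put $\hat h_t(\ell)=\frac1{2\pi}\int h_t(r)e^{-ir\ell}dr$.

Fourier inversion in the principal series character formula gives, for $\gamma\in S$,
$$\operatorname{Tr}^H_\gamma f_t(D)=a_\gamma\hat h_t(\ell_\gamma),\qquad a_\gamma=\frac{\ell_{\gamma_0}}{2\sinh(\ell_\gamma/2)},$$
where $\gamma_0$ is the primitive root of $\gamma$. The factor $1/3$ from inversion on the centre cancels the factor $3$ in the covolume $3\ell_{\gamma_0}$ of $\langle\gamma_0\rangle$ in its centraliser.

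For $\alpha\in\{0,\pm\frac13\}$, let $\frac14+r_{\alpha,l}^2$ be the eigenvalues of $\Omega$ on functions on $H\backslash G$ with $-iZ=\alpha$. Selberg's trace formula with weight [He, Ch. 4] states that
$$\sum_lh_t(r_{\alpha,l})=I_\alpha(h_t)+\sum_{(\gamma)\ne(e)}\omega_\alpha(z_\gamma)\,a_\gamma\hat h_t(\ell_\gamma).$$
Here the $\omega_\alpha$ are the three characters of the centre, and $|I_\alpha(h)|\le C\int_{\mathbb R}|h(r)|(1+|r|)\,dr$. Adding the three formulas gives, for $t\ge1$,
$$\sum_{(\gamma)\subset S}\operatorname{Tr}_\gamma^Hf_t(D)=\tfrac13\sum_{\alpha,l}h_t(r_{\alpha,l})+O(1).$$

The terms with $r_{\alpha,l}^2+5j^2\ge0$ sum to $O(1)$ by Weyl's law. Finitely many terms remain. One with $r_{\alpha,l}^2+5j^2=-b^2$ is $O(e^{t(b^2-1/64)})$.

The inequality $A^2\ge0$ gives $r_{\alpha,l}^2\ge-\frac1{36}$ for $\alpha\ne0$. For $\alpha=0$ we have $r^2_{0,l}\ge-\frac14$, with equality only for the constant function. So the largest $b$ is $\frac13$, attained exactly for $r^2=-\frac14$ and $j=\pm\frac16$. Therefore
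$$\sum_{(\gamma)\subset S}\operatorname{Tr}^H_\gamma f_t(D)=\tfrac43\operatorname{Re}f_t\big(-\tfrac18+\tfrac i3\big)+O(e^{at}),\qquad a<\tfrac{55}{576}.\tag{6.2}$$

**Making $S$ one conjugacy class.** The group $G$ acts on the triple cover of $\mathbb{RP}^1$. An element of $H$ lies in $S$ exactly when it maps some proper closed arc with rational endpoints into its interior. The generators of $H$ act by computable maps, so $S$ can be enumerated recursively as $s_0,s_1,\dots$.

Put $g=s_0$, and form
$$H_1=\langle H,t_1,t_2,\dots\mid t_igt_i^{-1}=s_i\rangle,\qquad H_2=\langle H_1,x,y\mid t_i=x^iyx^{-i}\rangle .$$

In the HNN extension $H_1$, conjugacy between elements of $H$ is generated by conjugacy in $H$ and the moves $g^k\leftrightarrow s_i^k$. These preserve $S$. So the class of $g$ in $H_1$ meets $H$ exactly in $S$.

The group $H_2$ is the amalgam of $H_1$ and the free group on $x,y$ along the free subgroup $\langle t_1,t_2,\dots\rangle$. The retraction of $H_1$ onto that subgroup kills $g$, so no conjugate of $g$ in $H_1$ lies in it. Hence $g$ fixes only one vertex of the Bass–Serre tree, and its class in $H_2$ still meets $H$ exactly in $S$.

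Finally, $H_2$ is finitely generated and recursively presented. By Olshanskii and Sapir [OS], every such group embeds in a finitely presented group $\Gamma$ in such a way that non-conjugate elements remain non-conjugate.

Consider the $\Gamma$-covering $\Gamma\times_HG\to H\backslash G$. Its Dirac operator is a direct sum of copies of $D$. Its trace $\operatorname{Tr}_gf_t(D)$ is the sum over the $H$-classes contained in $(g)\cap H=S$, which is the left side of (6.2). ∎

## References

* [Ah] *Positive scalar curvature and higher $\widehat A$-genera*, arXiv:2612.11678.
* [BCM] A. J. Berrick, I. Chatterji, G. Mislin, *From acyclic groups to the Bass conjecture for amenable groups*, Math. Ann. 329 (2004).
* [BG] B. Botvinnik, P. Gilkey, *The eta invariant and metrics of positive scalar curvature*, Math. Ann. 302 (1995).
* [BGV] N. Berline, E. Getzler, M. Vergne, *Heat Kernels and Dirac Operators*, Springer, 1992.
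* [BZ] N. Bárcenas, R. Zeidler, *Positive scalar curvature and low-degree group homology*, Ann. K-Theory 3 (2018).
* [CGT] J. Cheeger, M. Gromov, M. Taylor, *Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds*, J. Differential Geom. 17 (1982).
* [CM] A. Connes, H. Moscovici, *Cyclic cohomology, the Novikov conjecture and hyperbolic groups*, Topology 29 (1990).
* [CWXY] X. Chen, J. Wang, Z. Xie, G. Yu, *Delocalized eta invariants, cyclic cohomology and higher rho invariants*, arXiv:1901.02378.
* [He] D. Hejhal, *The Selberg Trace Formula for PSL(2,ℝ)*, Vol. 1, Lecture Notes in Math. 548, 1976.
* [HR] N. Higson, J. Roe, *K-homology, assembly and rigidity theorems for relative eta invariants*, Pure Appl. Math. Q. 6 (2010).
* [HSU] H. Hess, R. Schrader, D. Uhlenbrock, *Kato's inequality and the spectral distribution of Laplacians on compact Riemannian manifolds*, J. Differential Geom. 15 (1980).
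* [HWW] P. Hochs, B.-L. Wang, H. Wang, *An equivariant Atiyah–Patodi–Singer index theorem for proper actions I: the index formula*, arXiv:1904.11146.
* [KT] D. Kan, W. Thurston, *Every connected space has the homology of a K(π,1)*, Topology 15 (1976).
* [Lo] J. Lott, *Delocalized $L^2$-invariants*, J. Funct. Anal. 169 (1999).
* [M+] Q. Ma, J. Wang, Z. Xie, G. Yu, B. Zhu, *Gromov's simplicial volume vanishing conjecture for positive scalar curvature*, arXiv:2606.29135.
* [O1] OpenAI, *The Bass trace conjecture and the characteristic-zero Kaplansky idempotent conjecture*, preprint, 2026.
* [O2] OpenAI, *A torsion-free counterexample to the Kadison–Kaplansky projection conjecture*, preprint, 2026.
* [OS] A. Yu. Olshanskii, M. Sapir, *The conjugacy problem and Higman embeddings*, Mem. Amer. Math. Soc. 170 (2004).
* [PS1] P. Piazza, T. Schick, *Bordism, rho-invariants and the Baum–Connes conjecture*, J. Noncommut. Geom. 1 (2007).
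* [PS2] P. Piazza, T. Schick, *Groups with torsion, bordism and rho invariants*, Pacific J. Math. 232 (2007).
* [Pu] M. Puschnigg, *New holomorphically closed subalgebras of C\*-algebras of hyperbolic groups*, Geom. Funct. Anal. 20 (2010).
* [WXY1] J. Wang, Z. Xie, G. Yu, *Approximations of delocalized eta invariants by their finite analogues*, arXiv:2003.03401.
* [WXY2] J. Wang, Z. Xie, G. Yu, *$\ell^1$-higher index, $\ell^1$-higher rho invariant and cyclic cohomology*, arXiv:2206.09913.
* [WY] S. Weinberger, G. Yu, *Finite part of operator K-theory for groups finitely embeddable into Hilbert space and the degree of nonrigidity of manifolds*, Geom. Topol. 19 (2015).
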